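\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\scL}{\mathscr{L}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}

\title[Optimal regularization by Volterra-L\'evy processes]{Local non-determinism and optimal regularization of differential equations by Volterra-L\'evy processes}
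\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that local non-determinism of index $H\in(0,1)$ is enough for an additive noise to regularize ODEs down to the optimal exponents. The noise need not be Gaussian, Markovian or locally bounded, and no Girsanov theorem is used. Fractional $\alpha$-stable processes are included for all $\alpha\in(0,2]$. On the line we obtain strong existence and pathwise uniqueness for drifts in $\cC^\beta$ with $\beta>\frac12-\frac1{2H}$, and for all subcritical $L^q$ drifts. In every dimension we construct a stochastic flow for subcritical drifts in $B^\beta_{p,\infty}$ with $p\ge2$ and $\beta>1-\frac1{2H}$, and we prove a theorem of Krylov--R\"ockner type. The results go beyond those available for fractional Brownian motion. They rest on a moment bound for the derivative of the flow, obtained from an expansion whose successive terms are damped at rapidly increasing rates.
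\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If a path $z$ in $\RR^d$ has a local time, then the averaged field $x\mapsto\int_0^tb(x+z_r)\dd r$ is the convolution of $b$ with the reflected local time, and can be far smoother than $b$. Since the work of Berman \cite{Berman}, the standard way of proving that a local time is regular has been to verify \emph{local non-determinism}, a quantitative form of approximate independence of increments. Catellier and Gubinelli \cite{CG} showed how regularity of the averaged field leads to well-posedness of
\begin{equation}\label{eq:sde}
X_t=x+\int_0^tb_r(X_r)\dd r+z_t,\qquad t\in[0,1],
\end{equation}
for irregular $b$. As usual, we study this equation through $\theta=X-z$, which should solve
\begin{equation}\label{eq:ode}
\theta_t=x+\int_0^tb_r(\theta_r+z_r)\dd r .
\end{equation}

Harang and Ling \cite{HL}, following \cite{HP}, carried out this program for Volterra-L\'evy processes $z_t=\int_0^tk(t,r)\dd\scL_r$. The model case is the fractional $\alpha$-stable process
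\begin{equation}\label{eq:fsp}
z_t=\int_0^t(t-r)^{H-1/\alpha}\dd\scL_r,\qquad \EE e^{i\la\xi,\scL_t\ra}=e^{-t|\xi|^\alpha},
\end{equation}
with $\alpha\in(0,2]$ and $H\in(0,1)$. When $Hd<1$, they solve \eqref{eq:ode} for drifts in the Sobolev space $W^{\beta,2}$ with $\beta>2+\frac d2-\frac1{2H}$. In this article we determine how far such a noise really regularizes.

Much better exponents are known for two special classes of noise. The first consists of Brownian motion and stable processes, for which $H=1/\alpha$. There the Kolmogorov equation provides Zvonkin's change of variables \cite{Zvonkin}. It gives strong well-posedness for subcritical integrable drifts in the Brownian case \cite{KR}, and for H\"older drifts of order $\beta>1-\frac\alpha2$ in the stable case \cite{Priola}. On the line, Athreya, Butkovsky and Mytnik \cite{ABM} reach distributions of order $\beta>\frac12-\frac\alpha2$.

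The second class is fractional Brownian motion. Drifts in $\cC^\beta$ with $\beta>1-\frac1{2H}$ are treated in \cite{CG,GG}, and Hess-Childs and Rowan \cite{HCR} showed that this exponent is sharp in the plane. Weak solutions exist for $\beta>\frac12-\frac1{2H}$ \cite{GG}. For $H\le\frac12$, Butkovsky and Mytnik \cite{BM} proved that they are unique in law, and on the line they obtained pathwise uniqueness in part of this range. For $H>\frac12$ even uniqueness in law is known only in a smaller range, see \cite{Lagelouze} and the references there. Pathwise uniqueness for the sign drift with $H>\frac12$ is a very recent result of S\"onmez and Mishura \cite{SM}. For drifts in $L^q$, weak solutions exist under the optimal condition $\frac dq<\frac1H-1$ \cite{BLMy}, see also \cite{BG}. Butkovsky, L\^e and Matsuda \cite{BLMa} prove strong well-posedness for $H<\frac12$ under further restrictions that come from Girsanov's theorem, among them $q\ge2Hd$. They leave Sobolev drifts with $H>\frac12$ as an open problem.

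For \eqref{eq:fsp} with $\alpha<2$ and $H\ne1/\alpha$, both of the main tools are missing. The process is not Markov, and translating $\scL$ by a non-zero absolutely continuous path produces a singular law. Moreover, $z$ has infinite variance, and for $H<1/\alpha$ its paths are unbounded on every interval \cite{ST}. We show that neither tool is needed: the exponents $1-\frac1{2H}$ and $\frac12-\frac1{2H}$ follow from local non-determinism itself.

\subsection{Main results}
We work on a probability space with a complete filtration $(\cF_t)$ and write $\EE_s=\EE[\,\cdot\,|\cF_s]$ and $z_{s,t}=z_t-z_s$. Our only assumption on the noise is the following conditional version of the local non-determinism of Berman \cite{Berman} and Nolan \cite{Nolan}.

\begin{defn}\label{def:LND}
Let $H\in(0,1)$. A progressively measurable process $z$ in $\RR^d$ is \emph{$H$-LND} if there are $D\ge1$ and $\mu\in(0,1]$ with the following properties.
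\begin{enumerate}[label=(\roman*),leftmargin=.35in]
\item For all integers $n,Q\ge1$, times $0\le t_0<\dots<t_n\le1$ and $\xi_1,\dots,\xi_n\in\RR^d$,
\[
\Big|\EE_{t_0}\exp\Big(i\sum_{k=1}^n\la\xi_k,z_{t_{k-1},t_k}\ra\Big)\Big|\le e^{(n+Q)^D}\Big(1+\max_k|\xi_k|(t_k-t_{k-1})^H\Big)^{-Q}.
\]
\item For all $s<t$ there is an $\cF_s$-measurable $m$ such that $\EE_s|z_t-m|^\mu\le D$.
\end{enumerate}
\end{defn}

Proposition \ref{prop:volterra} verifies this for a large class of Volterra-L\'evy processes. The class contains \eqref{eq:fsp} for all $\alpha$ and $H$, and it contains fractional Brownian motion. From now on $z$ is $H$-LND.

Let $B^\beta_p=B^\beta_{p,\infty}(\RR^d)$ and $\cC^\beta=B^\beta_\infty$. Drifts may depend on time, and $\|b\|_{\beta,p}$ is the norm of $L^\infty_tB^\beta_p$. We use exponents satisfying
\begin{equation}\label{eq:sub}
p\in[2,\infty],\qquad \beta<1,\qquad \beta-\frac dp>1-\frac1H .
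\end{equation}
The last inequality says that the drift is subcritical for the scaling of the noise. By Besov embedding, the condition $\beta<1$ is no restriction.

We call a function of $(t,x)$ \emph{regular} if it is bounded, Borel, continuous in $x$, and its spatial Fourier transform is supported in a fixed ball. For regular $b$, let $\varphi_{s,t}(x)$ be the classical solution of \eqref{eq:ode} started from $x$ at time $s$. Our basic estimate concerns the derivative of this flow.

\begin{thm}\label{thm:jac}
Assume \eqref{eq:sub}, and let $b$ be regular with $\|b\|_{\beta,p}\le M$. Let $s\le t$ and let $Y$ be $\cF_s$-measurable.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=.35in]
\item If $\beta>\frac12-\frac1{2H}$, then $\EE_s\det\nabla\varphi_{s,t}(Y)\le C$.
\item If $\beta>1-\frac1{2H}$, then $\EE_s|\nabla\varphi_{s,t}(Y)|^m\le C_m$ for every $m\ge1$.
\end{enumerate}
The constants are deterministic, do not depend on $s,t,Y$, and depend on $b$ only through $M$.
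\end{thm}

We say that $b$ is \emph{admissible} if $b\in L^\infty_tB^\beta_p$ for some exponents satisfying \eqref{eq:sub} and
\[
\beta>\frac12-\frac1{2H}\quad\text{if }d=1,\qquad\qquad\beta>1-\frac1{2H}\quad\text{if }d\ge2 .
\]
Let $b^n=S_nb$ be the Littlewood--Paley approximations of $b$, let $\varphi^n$ be their flows, and put $\theta^n_t=\varphi^n_{0,t}(x)$.

\begin{defn}\label{def:sol}
Let $\theta$ be continuous and adapted.
\begin{enumerate}[label=(\alph*),leftmargin=.35in]
\item If $b$ is a Borel function, $\theta$ is a solution if, almost surely, $\int_0^1|b_r(\theta_r+z_r)|\dd r<\infty$ and \eqref{eq:ode} holds.
\item If $b$ is a distribution, $\theta$ is a solution if $\theta_t=x+\lim_n\int_0^tb^n_r(\theta_r+z_r)\dd r$ in probability for each $t$, and $\|\theta_{s,t}\|_{L^2(\Omega)}\le C|t-s|^{(1+H)/2}$ for some $C$ and all $s,t$.
\end{enumerate}
\end{defn}

Part (b) includes the class of solutions used in \cite{BM}.

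\begin{thm}\label{thm:strong}
Let $b$ be admissible, and assume one of the following:
\begin{enumerate}[label={\rm(\alph*)},leftmargin=.35in]
\item $b\in L^\infty_tL^q$ for some $q\in[1,\infty]$ with $\frac dq<\frac1H-1$;
\item $b\in L^\infty_t\cC^{-\sigma}$ for some $0<\sigma<\frac1{2H}-\frac12$.
\end{enumerate}
Then for every $x$, equation \eqref{eq:ode} has exactly one solution in the corresponding sense of Definition \ref{def:sol}, and $\sup_t\EE|\theta_t-\theta^n_t|\to0$. In particular, the solution is adapted to the completed filtration of $z$, and its law is determined by that of $z$. In case {\rm(b)} there is $\delta>0$ such that
\begin{equation}\label{eq:stabY}
\sup_t\EE|\theta_t-\tilde\theta_t|\le C\big(|x-\tilde x|+\|b-\tilde b\|_{-\sigma,\infty}^\delta\big)
\end{equation}
for $b,\tilde b$ in any bounded subset of $L^\infty_tB^\beta_p\cap L^\infty_t\cC^{-\sigma}$.
\end{thm}

\begin{cor}\label{cor:main}
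Strong existence and pathwise uniqueness hold for \eqref{eq:sde} in each of the following cases:
\begin{enumerate}[label={\rm(\roman*)},leftmargin=.35in]
\item $d=1$ and $b\in L^\infty_t\cC^\beta$ with $\beta>\frac12-\frac1{2H}$;
\item $d=1$ and $b\in L^\infty_tL^q$ with $q\in[1,\infty]$ and $\frac1q<\frac1H-1$;
\item $d\ge2$ and $b\in L^\infty_tL^q$ with $q\in[1,\infty]$, $\frac dq<\frac1H-1$ and $d(\frac1q-\frac12)_+<\frac1{2H}-1$;
\item $d\ge2$, $H\ge\frac12$ and $b\in L^\infty_tB^\beta_p$ with \eqref{eq:sub} and $\beta>1-\frac1{2H}$.
\end{enumerate}
\end{cor}

Part (i) extends the theorem of \cite{ABM} to every $H$-LND noise, with no loss in the exponent. For $H<\frac12$ and $q\ge2$, part (iii) covers the whole subcritical range. For fractional Brownian motion and drifts bounded in time, (iii) removes the restriction $q\ge2Hd$ from the strong well-posedness theorem of \cite{BLMa}, and (iv) answers the question left open there.

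The next theorem contains our results on flows and on uniqueness among paths that need not be adapted.

\begin{thm}\label{thm:flow}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)},leftmargin=.35in]
\item Let $b\in L^\infty_tB^\beta_p$ with \eqref{eq:sub} and $\beta>1-\frac1{2H}$. Almost surely, $\varphi^n$ converges locally uniformly in $(s,t,x)$ to a limit $\varphi$ with $\varphi_{s,t}=\varphi_{r,t}\circ\varphi_{s,r}$. For every $\kappa<1$, the limit is locally $\kappa$-H\"older in $x$, uniformly in $s,t$. For $m\ge1$ and $b,\tilde b$ in a bounded set,
\begin{equation}\label{eq:stabI}
\|\varphi_{s,t}(x)-\tilde\varphi_{s,t}(\tilde x)\|_{L^m(\Omega)}\le C_m\big(|x-\tilde x|+\|b-\tilde b\|_{\beta-1,p}\big).
\end{equation}
\item Suppose in addition that $p=\infty$, and let $\frac12<\gamma<1-(1-\beta)H$. Almost surely, for all $x$, the path $\varphi_{0,\cdot}(x)$ is the only $\gamma$-H\"older solution of \eqref{eq:ode} in the non-linear Young sense of Appendix \ref{app:young}.
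\item Let $d=1$, $x\in\RR$, and let $b$ be bounded and Borel. For almost every path of $z$, exactly one continuous function solves \eqref{eq:ode}.
\end{enumerate}
\end{thm}

Part (iii) is Davie's theorem \cite{Davie} on the line, for every $H$-LND noise. For the Sobolev drifts of \cite{HL}, part (ii) gains one derivative with the same notion of solution, and Theorem \ref{thm:strong}(b) gains three halves. Part (i) reaches $\beta>\max\{1-\frac1{2H},1+\frac d2-\frac1H\}$. The condition $Hd<1$ is not needed.

Both regularity exponents are optimal for every fractional stable process, in the following sense.

\begin{thm}\label{thm:sharp}
Let $z$ be given by \eqref{eq:fsp}.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=.35in]
\item If $d=1$, there is a sequence of regular drifts tending to $0$ in $L^\infty_t\cC^\beta$ for all $\beta<\frac12-\frac1{2H}$, along which $\EE\varphi_{0,1}(0)$ tends to a positive limit.
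\item If $d\ge2$ and $\beta<1-\frac1{2H}$, then $\sup_x\EE|\nabla\varphi_{0,1}(x)|^2$ is unbounded over the regular drifts in a ball of $\cC^\beta$.
\end{enumerate}
\end{thm}

For fractional Brownian motion with $H\ge\frac12$ in the plane, uniqueness itself fails below $1-\frac1{2H}$ by \cite{HCR}. We do not treat the endpoints, the range $H\ge1$, or uniqueness in law between the two exponents when $d\ge2$. For drifts in Theorem \ref{thm:flow}(i) that satisfy neither (a) nor (b), the solution is characterized only as the limit of smooth approximations.

Let us explain the proof of Theorem \ref{thm:jac}. Expanding the derivative of the flow in powers of $b$ gives iterated integrals along $z$, related to those in \cite{Davie,BNP}. Local non-determinism bounds each of them at the optimal regularity. However, the constants grow like $e^{n^B}$ with the order $n$, so these bounds cannot be summed. We therefore insert a factor $e^{-\lambda_kh}$ into the $k$-th time integral, with $\lambda_k=e^{k^B}$. The damped series converges, for the same reason as in Borel's lemma on Taylor series. It solves the backward equation only up to an error, but the conditional expectation of this error is bounded. Positivity and Gronwall's lemma then absorb the error. This construction takes the place of the Zvonkin transform, whose resolvent form \cite{FGP} uses a single rate $\lambda$.

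\subsection{Structure of the paper}
Section \ref{sec:besov} contains two product estimates. In Section \ref{sec:volterra} we verify Definition \ref{def:LND} for Volterra-L\'evy processes and turn it into a smoothing estimate. Theorem \ref{thm:jac} is proved in Section \ref{sec:moments}, and the remaining results in Section \ref{sec:reg}. The appendices recall stochastic sewing and non-linear Young integration.

\subsection{Notation}
We write $\lesssim$ for inequalities up to a constant depending on the exponents, on the constants in Definition \ref{def:LND}, and on the stated bounds for the drifts. Matrices carry the Hilbert--Schmidt norm. The norm of $L^m(\Omega)$ is $\|\cdot\|_m$. The \emph{spectrum} of a function is the support of its Fourier transform, and $\tau_yf=f(\cdot+y)$. Time-dependent coefficients are jointly Borel, and norms in $L^\infty_t$ are suprema over all $t\in[0,1]$.

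\section{Besov spaces and distributions}\label{sec:besov}

Fix a smooth radial function $\chi$ that equals $1$ on $\{|\xi|\le1\}$ and vanishes on $\{|\xi|\ge2\}$. Let $S_j$ be the Fourier multiplier with symbol $\chi(2^{-j}\cdot)$, and put $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. The spectrum of $\Delta_jf$ lies in $\cA_j$, where
\[
\cA_0=\{|\xi|\le2\},\qquad\cA_j=\{2^{j-1}\le|\xi|\le2^{j+1}\}\quad(j\ge1).
\]
The norm of $B^\beta_p$ is $\|f\|_{\beta,p}=\sup_j2^{j\beta}\|\Delta_jf\|_{L^p}$. We use Bernstein's inequalities freely, as well as the embeddings
\[
L^p\subset B^0_p,\qquad W^{\beta,2}\subset B^\beta_2,\qquad B^\beta_p\subset B^{\beta-d/p+d/p'}_{p'}\quad(p'\ge p),
\]
see \cite{BCD}. If $b\in L^\infty_tB^\beta_p$, then $b^n$ is regular and $\|b^n\|_{\beta,p}\lesssim\|b\|_{\beta,p}$. Moreover, $\|b-b^n\|_{\beta',p}\lesssim2^{-n(\beta-\beta')}\|b\|_{\beta,p}$ for $\beta'<\beta$.

\begin{lem}\label{lem:prod}
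Let $p\in[2,\infty]$, let $f\in L^p$ have spectrum in $\cA_i$, and let $g,b$ be regular.
\begin{enumerate}[label={\rm(\roman*)},leftmargin=.35in]
\item If $a>0$ and $a'\ge a\vee\frac dp$, then $\|\Delta_j(gf)\|_{L^p}\lesssim2^{aj+a'i}\|g\|_{-a,p}\|f\|_{L^p}$.
\item If also $a+a'>1$, then $\|\Delta_j(b\cdot\nabla f)\|_{L^p}\lesssim2^{aj+a'i}\|b\|_{1-a,p}\|f\|_{L^p}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $l=i\vee j$. We may apply Bernstein's inequality either to $f$, from $L^p$ to $L^\infty$, or to $\Delta_j$, from $L^{p/2}$ to $L^p$. Hence, for any $h\in L^p$,
\begin{equation}\label{eq:bern}
\|\Delta_j(hf)\|_{L^p}\lesssim2^{(i\wedge j)d/p}\|h\|_{L^p}\|f\|_{L^p}.
\end{equation}
Considering the cases $i\le j$ and $i>j$ separately, we also see that
\begin{equation}\label{eq:exps}
(i\wedge j)\tfrac dp+al\le aj+a'i .
\end{equation}
In (i) we can replace $g$ by $S_{l+3}g$, whose $L^p$ norm is $\lesssim2^{al}\|g\|_{-a,p}$. The claim follows from \eqref{eq:bern} and \eqref{eq:exps}.

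In (ii), suppose first that $|i-j|\ge3$. Then only the blocks $\Delta_kb$ with $|k-l|\le3$ contribute. Their $L^p$ norms are $\lesssim2^{(a-1)l}\|b\|_{1-a,p}$, and $\|\nabla f\|_{L^p}\lesssim2^l\|f\|_{L^p}$, so we conclude in the same way. If $|i-j|\le2$, we replace $b$ by $S_{i+5}b$ and use
\[
\|S_{i+5}b\|_{L^\infty}\lesssim\|b\|_{1-a,p}\sum_{k\le i+5}2^{k(a+d/p-1)}\lesssim\|b\|_{1-a,p}2^{i(a+a'-1)}.\qedhere
\]
\end{proof}

\section{Volterra-L\'evy processes and local non-determinism}\label{sec:volterra}

\subsection{A criterion and examples}
Let $\scL$ be an $(\cF_t)$-L\'evy process in $\RR^d$ with $\EE e^{i\la\xi,\scL_t\ra}=e^{-t\psi(\xi)}$. Let $k$ be a real kernel with $k(t,r)=0$ for $r\ge t$.

\begin{prop}\label{prop:volterra}
Suppose that $z_t=\int_0^tk(t,r)\dd\scL_r$ is well defined and progressively measurable, and that $\sup_t\EE|z_t|^\mu<\infty$ for some $\mu\in(0,1]$. Suppose that, for some $\alpha\in(0,2]$, $H\in(0,1)$ and $c,C>0$, we have $\operatorname{Re}\psi(\xi)\ge c|\xi|^\alpha-C$ and
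\begin{equation}\label{eq:kernel}
c(t-s)^{\alpha H}\le\int_s^t|k(t,r)|^\alpha\dd r,\qquad\int_0^t|k(t,r)-k(s,r)|^\alpha\dd r\le C(t-s)^{\alpha H}
\end{equation}
for all $s<t$. Then $z$ is $H$-LND.
\end{prop}

The two lower bounds correspond to the $(\alpha,\zeta)$-LND condition of \cite{HL} with $\zeta=\alpha H$. The upper bound is an additional hypothesis, which lets us pass from one increment to several.

\begin{proof}
For $1\le l\le n$ put
\[
f_l(r)=\sum_{j\le l}\xi_j\big(k(t_j,r)-k(t_{j-1},r)\big),\qquad I_l=\int_{t_0}^{t_n}|f_l|^\alpha\dd r,\qquad u_l=|\xi_l|(t_l-t_{l-1})^H.
\]
On $(t_{l-1},t_l)$ we have $f_l=\xi_lk(t_l,\cdot)$, so $I_l\ge cu_l^\alpha$. By the upper bound in \eqref{eq:kernel},
\[
I_{l-1}\le2(I_l+Cu_l^\alpha)\le2(1+C/c)I_l .
\]
Thus $u=\max_lu_l$ satisfies $cI_n\ge C_1^{-n}u^\alpha$ for some $C_1\ge1$. The integral over $[0,t_0]$ is $\cF_{t_0}$-measurable, and the integral over $(t_0,t_n]$ is independent of $\cF_{t_0}$. Hence the left side in Definition \ref{def:LND}(i) equals
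\[
\exp\Big(-\int_{t_0}^{t_n}\operatorname{Re}\psi(f_n(r))\dd r\Big)\le e^C\exp(-C_1^{-n}u^\alpha).
\]
Since $u^Q\exp(-C_1^{-n}u^\alpha)\le(C_1^nQ/\alpha)^{Q/\alpha}$, property (i) follows.

For (ii), write $z_t=U+V$, where $U$ is $\cF_s$-measurable and $V$ is independent of $\cF_s$. By Fubini's theorem there is $y\in\RR^d$ with $\EE|y+V|^\mu\le\EE|z_t|^\mu$. Take $m=U-y$.
\end{proof}

\begin{ex}[Fractional stable processes]
For the kernel in \eqref{eq:fsp}, a change of variables gives
\begin{equation}\label{eq:scale}
\int_0^t|k(t,r)-k(s,r)|^\alpha\dd r=(t-s)^{\alpha H}\Big(\frac1{\alpha H}+\int_0^{\frac s{t-s}}\big|(1+u)^{H-\frac1\alpha}-u^{H-\frac1\alpha}\big|^\alpha\dd u\Big).
\end{equation}
The first term is the contribution of $[s,t]$. The last integral converges on $(0,\infty)$ because $0<H<1$. The process is therefore continuous in probability and has a progressively measurable version. Its moments of any order less than $\alpha$ are bounded. So \eqref{eq:fsp} is $H$-LND for all $\alpha\in(0,2]$ and $H\in(0,1)$. The same holds when $\scL$ has independent symmetric $\alpha$-stable coordinates.
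\end{ex}

\begin{ex}[Other noises]
Fractional Brownian motion satisfies \eqref{eq:kernel} with $\alpha=2$ and its usual Volterra kernel. Taking $k=1$ on $\{r<t\}$, we see that a L\'evy process with some finite positive moment is $\frac1\alpha$-LND whenever $\operatorname{Re}\psi(\xi)\ge c|\xi|^\alpha-C$ with $\alpha>1$. Finally, let $z$ be $H$-LND, let $\mathcal G$ be independent of $\cF_1$, and let $w$ be any process that is jointly measurable in time and $\mathcal G$. Then $z+w$ is $H$-LND for the filtration $\cF_t\vee\mathcal G$. This covers the linear fractional stable motion with stationary increments.
\end{ex}

\subsection{A smoothing estimate}
The next lemma converts decay of the characteristic function into a bound in the supremum norm. We need to keep track of the dependence on $n$, but only roughly.

\begin{lem}\label{lem:block}
Let $\eps>0$ and $N\in\NN$. There is $B\ge1$ with the following property. Let $t_0<\dots<t_n$, $h_k=t_k-t_{k-1}$ and $Z=(z_{t_0,t_1},\dots,z_{t_{n-1},t_n})$. Let $G$ be a bounded continuous function on $(\RR^d)^n$ with spectrum in $\cA_{j_1}\times\dots\times\cA_{j_n}$. Then, for every $\cF_{t_0}$-measurable $Y$,
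\[
|\EE_{t_0}G(Y+Z)|\le e^{Bn^B}\|G\|_{L^\infty}\prod_{k=1}^nh_k^{-\eps}\big(1\vee2^{j_k}h_k^H\big)^{-N}.
\]
\end{lem}

\begin{proof}
Assume $\|G\|_{L^\infty}\le1$. Put $u=\max_k(1\vee2^{j_k}h_k^H)$ and $h=\min_kh_k$. It suffices to prove the bound $e^{Bn^B}h^{-\eps}u^{-Nn}$. This is trivial unless $u^{Nn}>h^{-\eps}$, which we now assume. Then $u>1$, so $u=2^{j_l}h_l^H$ for some $l$ with $j_l\ge1$. Also $2^{j_k}\le u/h\le u^{1+Nn/\eps}$ for all $k$.

By Definition \ref{def:LND}(ii), there are $\cF_{t_0}$-measurable $m_k$ with $\EE_{t_0}|Z_k-m_k|^\mu\le2D$. Fix a Schwartz function $w$ on $\RR^d$ with $|w|\le w(0)=1$ and spectrum in $\{|\xi|\le\frac12\}$. Set
\[
R=u^{Nn/\mu},\qquad W(y)=\prod_kw\big((y_k-m_k)/R\big).
\]
Since $|1-w(y)|\lesssim|y|^\mu$, we have $\EE_{t_0}|1-W(Z)|\lesssim nu^{-Nn}$.

The $\cF_{t_0}$-measurable function $F=G(Y+\cdot)W$ has $L^1$ norm at most $(CR^d)^n$. Its spectrum lies in a deterministic set of volume at most $\prod_kC2^{dj_k}$, on which $|\xi_l|h_l^H\ge u/4$. Fourier inversion and Definition \ref{def:LND}(i) give
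\[
|\EE_{t_0}F(Z)|\le C^nu^{nd(Nn/\mu+1+Nn/\eps)}e^{(n+Q)^D}(u/4)^{-Q}.
\]
Take $Q=C'n^2$, with an integer $C'$ so large that the total power of $u$ is at most $-Nn$. The remaining factor is at most $e^{Bn^B}$ for a suitable $B$.
\end{proof}

For $0<\sigma<N$ and $h\le1$ we have
\begin{equation}\label{eq:geom}
\sum_{j\ge0}2^{\sigma j}(1\vee2^jh^H)^{-N}\lesssim h^{-\sigma H}.
\end{equation}
Apply the lemma with $n=1$ to the blocks of a bounded uniformly continuous function $f$. This gives, for $\sigma,\eps>0$ and $\cF_s$-measurable $Y$,
\begin{equation}\label{eq:onepoint}
|\EE_sf(Y+z_t)|\lesssim(t-s)^{-\sigma H-\eps}\|f\|_{-\sigma,\infty}.
\end{equation}

\section{Moments of the derivative of the flow}\label{sec:moments}

\subsection{The damped expansion}
Let $b$ be a regular drift, and let $c$ be a regular function with values in $\RR^{\ell\times\ell}$. Define matrices $\Gamma_{s,t}(x)$ by
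\begin{equation}\label{eq:Gamma}
\Gamma_{s,t}(x)=I+\int_s^t\Gamma_{s,r}(x)\,c_r(\varphi_{s,r}(x)+z_r)\dd r .
\end{equation}
For $f:\RR^d\to\RR^\ell$ put $\cB_tf=b_t\cdot\nabla f+c_tf$.

\begin{prop}\label{prop:core}
Let $p\in[1,\infty]$, $a>0$ and $a'\ge\frac dp$ satisfy $a+a'<\frac1H$. There are $\delta>0$ and a non-decreasing function $K:\RR_+\to\RR_+$, both independent of $b$ and $c$, with the following property. Suppose that
\begin{equation}\label{eq:hyp}
\|c\|_{-a,p}\le M,\qquad\|\Delta_j\cB_tf\|_{L^p}\le M2^{aj+a'i}\|f\|_{L^p}
\end{equation}
for all $t,i,j$ and all $f\in L^p$ with spectrum in $\cA_i$. Then, for $s\le t$ and $\cF_s$-measurable $Y$,
\begin{equation}\label{eq:core}
|\EE_s\Gamma_{s,t}(Y)|\le K\big(M(t-s)^\delta\big)\Big(1+\int_s^t\EE_s|\Gamma_{s,r}(Y)|\dd r\Big).
\end{equation}
\end{prop}

\begin{proof}
Define $\delta$ by $3\delta=1-H(a+a')$. Let $B$ be given by Lemma \ref{lem:block} for $\eps=\delta$ and some $N>a+a'$, and set
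\[
\lambda_k=\exp(k^B),\qquad k\ge1 .
\]

\emph{Step 1: a pathwise identity.} Let $\cB^z_v=\tau_{z_v}\cB_v\tau_{-z_v}$. This is the operator $\cB_v$ with its coefficients evaluated at $x+z_v$. Fix a unit vector $e\in\RR^\ell$. For $r\in[s,t]$ define
\[
u_0(r,\cdot)=e,\qquad u_n(r,\cdot)=\int_r^t\exp(-\lambda_n(v-r))\,\cB^z_vu_{n-1}(v,\cdot)\dd v .
\]
These random functions are not adapted. For $n\ge1$ they satisfy
\[
\partial_ru_n=\lambda_nu_n-\cB^z_ru_{n-1},\qquad u_n(t,\cdot)=0 .
\]

If $b$ and $c$ have spectrum in the ball of radius $\Lambda$, then $u_n(r,\cdot)$ has spectrum in the ball of radius $n\Lambda$. Bernstein's inequality gives $\|u_n\|_{L^\infty}\le C_*^n\,n!/(\lambda_1\cdots\lambda_n)$, where $C_*$ is deterministic and depends on $b$ and $c$. Hence the series
\[
U=\sum_{n\ge0}u_n,\qquad R=\sum_{n\ge1}\lambda_nu_n
\]
converge uniformly in $(\omega,r,x)$, together with all their spatial derivatives. The constant $C_*$ is used for this purpose only. Summing the equations for $u_n$, we get $\partial_rU+\cB^z_rU=R$ and $U(t,\cdot)=e$. The chain rule, applied to $r\mapsto\Gamma_{s,r}(Y)U(r,\varphi_{s,r}(Y))$, yields
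\begin{equation}\label{eq:identity}
\Gamma_{s,t}(Y)e=U(s,Y)+\int_s^t\Gamma_{s,r}(Y)R(r,\varphi_{s,r}(Y))\dd r .
\end{equation}

\emph{Step 2: the conditional expectation of $u_n$.} Fix $r\in[s,t]$ and an $\cF_r$-measurable point $Y'$. With $t_0=r$ and $h_k=t_k-t_{k-1}$, we have
\[
u_n(r,Y')=\int_{r<t_1<\dots<t_n<t}\exp\Big(-\sum_{k=1}^n\lambda_{n+1-k}h_k\Big)\big(\cB^z_{t_1}\cdots\cB^z_{t_n}e\big)(Y')\dd t_1\cdots\dd t_n .
\]
Neighbouring translations in the product combine into translations by increments of $z$. Inserting Littlewood--Paley decompositions, we obtain the finite sum
\[
\big(\cB^z_{t_1}\cdots\cB^z_{t_n}e\big)(Y')=\sum_{j_1,\dots,j_n}G_j\big(Y'+z_r+z_{t_0,t_1},z_{t_1,t_2},\dots,z_{t_{n-1},t_n}\big),
\]
where $G_j$ is the deterministic function
\[
G_j(y)=\big(\tau_{y_1}\Delta_{j_1}\cB_{t_1}\,\tau_{y_2}\Delta_{j_2}\cB_{t_2}\cdots\tau_{y_n}\Delta_{j_n}\cB_{t_n}e\big)(0).
\]
If $\phi$ is a Schwartz function whose Fourier transform vanishes on $\cA_{j_k}$, then $\int\phi(y_k)\tau_{y_k}\Delta_{j_k}\dd y_k=0$. Therefore $G_j$ has spectrum in $\cA_{j_1}\times\dots\times\cA_{j_n}$.

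Since $\cB_{t_n}e=c_{t_n}e$, Bernstein's inequality and \eqref{eq:hyp} give
\[
\|G_j\|_{L^\infty}\lesssim2^{j_1d/p}M^n\prod_{k=1}^n2^{aj_k}\prod_{k=2}^n2^{a'j_k}\le M^n\prod_{k=1}^n2^{(a+a')j_k}.
\]
By Lemma \ref{lem:block} and \eqref{eq:geom},
\[
\big|\EE_r\big(\cB^z_{t_1}\cdots\cB^z_{t_n}e\big)(Y')\big|\le(CM)^n\exp(Bn^B)\prod_{k=1}^nh_k^{2\delta-1}.
\]
Now $\int_0^{t-s}\exp(-\lambda h)h^{2\delta-1}\dd h\lesssim(t-s)^\delta\lambda^{-\delta}$ and $\sum_{k\le n}k^B\ge n^{B+1}/(B+1)$. Hence
\[
\lambda_n|\EE_ru_n(r,Y')|\le\big(CM(t-s)^\delta\big)^n\exp\Big((B+1)n^B-\frac{\delta\,n^{B+1}}{B+1}\Big).
\]

\emph{Step 3: conclusion.} The function
\[
K(y)=1+\sum_{n\ge1}(Cy)^n\exp\Big((B+1)n^B-\frac{\delta\,n^{B+1}}{B+1}\Big)
\]
is finite for every $y\ge0$. By Step 2, both $|\EE_rU(r,Y')|$ and $|\EE_rR(r,Y')|$ are at most $K(M(t-s)^\delta)$. Apply $\EE_s$ to \eqref{eq:identity}, and condition on $\cF_r$ inside the integral. Since $\Gamma_{s,r}(Y)$ and $\varphi_{s,r}(Y)$ are $\cF_r$-measurable, we obtain \eqref{eq:core}.
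\end{proof}

\subsection{Proof of Theorem \ref{thm:jac}}
When $\Gamma$ has a positivity property, \eqref{eq:core} becomes a Gronwall inequality for the continuous function $t\mapsto\|\EE_s|\Gamma_{s,t}(Y)|\|_\infty$. We use this in two ways.

\begin{proof}[Proof of part {\rm(i)}]
We may assume $\beta<0$. Indeed, if $\beta\ge0$, choose $p'\ge p$ with $d/p'=(d/p-\beta)_+$. Then $B^\beta_p\subset B^{-\eps}_{p'}$, and the pair $(-\eps,p')$ satisfies the hypotheses for small $\eps>0$.

Put $\sigma=-\beta$, $\ell=1$ and $c=\operatorname{div}b$. Then $\Gamma_{s,t}=\det\nabla\varphi_{s,t}>0$ and $\cB_tf=\operatorname{div}(b_tf)$. By Lemma \ref{lem:prod}(i), condition \eqref{eq:hyp} holds with $a=1+\sigma$, $a'=\sigma\vee\frac dp$ and a multiple of $M$. The requirement $a+a'<\frac1H$ reads
\[
1+2\sigma<\frac1H\qquad\text{and}\qquad1+\sigma+\frac dp<\frac1H .
\]
These are exactly our assumptions. Since $|\EE_s\Gamma|=\EE_s|\Gamma|$, Gronwall's lemma finishes the proof.
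\end{proof}

Part (ii) is the case $g=\nabla b$ of the next lemma.

\begin{lem}\label{lem:linear}
Assume \eqref{eq:sub} and $\beta>1-\frac1{2H}$. Let $b$ be a regular drift and $g$ a regular function with values in square matrices, with $\|b\|_{\beta,p}+\|g\|_{\beta-1,p}\le M$. Let $Y$ be $\cF_s$-measurable, and let $V$ solve $\dot V_t=g_t(\varphi_{s,t}(Y)+z_t)V_t$ with $V_s=I$. Then there is $\delta>0$ such that, for every $m\in\NN$,
\[
\EE_s|V_t|^{2m}\lesssim1,\qquad\|\varphi_{s,t}(Y)-Y\|_m\lesssim(t-s)^\delta .
\]
\end{lem}

\begin{proof}
Put $a=1-\beta$. The assumptions say that $a+(a\vee\frac dp)<\frac1H$. Since $H<1$, we can choose $a'\ge a\vee\frac dp$ with $1<a+a'<\frac1H$. By Lemma \ref{lem:prod}, condition \eqref{eq:hyp} then holds for any regular $c$, with constant $C(\|b\|_{\beta,p}+\|c\|_{\beta-1,p})$.

The tensor power $\Gamma_{s,t}=(V_t^{\mathsf T})^{\otimes2m}$ solves \eqref{eq:Gamma} with
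\[
c=\sum I\otimes\dots\otimes g^{\mathsf T}\otimes\dots\otimes I,
\]
where the sum runs over the $2m$ positions of $g^{\mathsf T}$. Let $(e_i)$ be the standard basis and $\mathbf e=(\sum_ie_i\otimes e_i)^{\otimes m}$. Then
\[
\la\mathbf e,\Gamma_{s,t}\mathbf e\ra=|V_t|^{2m}=|\Gamma_{s,t}| .
\]
Hence $\EE_s|\Gamma_{s,t}|\le|\mathbf e|^2|\EE_s\Gamma_{s,t}|$, and the first bound follows from \eqref{eq:core} and Gronwall's lemma.

For the second bound, fix $s<t$ and a unit vector $v\in\RR^d$. Take $\delta$ from Proposition \ref{prop:core}, $\ell=1$ and $c=(t-s)^{-\delta}\la v,b\ra$. Now \eqref{eq:hyp} holds with constant $CM(t-s)^{-\delta}$. So the factor in \eqref{eq:core} is at most $K(CM)$ on every subinterval of $[s,t]$. Gronwall's lemma gives
\[
\EE\exp\big((t-s)^{-\delta}\la v,\varphi_{s,t}(Y)-Y\ra\big)\lesssim1,
\]
which implies the claim.
\end{proof}

\section{Regularization of ODEs perturbed by locally non-deterministic processes}\label{sec:reg}

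On the line, the derivative of the flow is positive and equals its determinant. So Theorem \ref{thm:jac} shows, in every dimension, that
\begin{equation}\label{eq:L1}
\EE_s|\nabla\varphi_{s,t}(Y)|\lesssim1,\qquad\EE_s|\varphi_{s,t}(Y)-\varphi_{s,t}(Y')|\lesssim|Y-Y'|
\end{equation}
for $\cF_s$-measurable $Y,Y'$, uniformly over regular drifts bounded in an admissible space. This is the only use of admissibility in the proof of Theorem \ref{thm:strong}.

\subsection{Integrable drifts}
We need a Krylov-type estimate. Related bounds are obtained by sewing in \cite{BLMy,BG}.

\begin{lem}\label{lem:krylov}
Let $q\in[1,\infty)$ satisfy $\frac dq<\frac1H-1$. There are $\rho<\infty$ and $\nu>0$ such that, for every adapted absolutely continuous $\theta$ and every Borel $f\ge0$,
\[
\EE\int_s^tf_v(\theta_v+z_v)\dd v\lesssim(t-s)^\nu\|f\|_{L^\rho_tL^q}\Big(1+\EE\int_s^t|\dot\theta_u|\dd u\Big).
\]
\end{lem}

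\begin{proof}
Fix $\vartheta\in(H(1+\frac dq),1)$, and choose $\rho<\infty$ with $\nu=1-\vartheta-\frac1\rho>0$. For $f\in C^\infty_c$ write
\[
f_v(\theta_v+z_v)=f_v(\theta_s+z_v)+\int_s^v\nabla f_v(\theta_u+z_v)\cdot\dot\theta_u\dd u .
\]
Both $f_v$ and $\nabla f_v$ have $\cC^{-1-d/q}$ norm $\lesssim\|f_v\|_{L^q}$. Conditioning on $\cF_s$ and on $\cF_u$, we obtain from \eqref{eq:onepoint}
\[
\EE f_v(\theta_v+z_v)\lesssim\|f_v\|_{L^q}\Big((v-s)^{-\vartheta}+\int_s^v(v-u)^{-\vartheta}\EE|\dot\theta_u|\dd u\Big).
\]
Integrate in $v$ and apply H\"older's inequality. The bound extends to lower semicontinuous $f\ge0$ by monotone convergence, and then to Borel $f\ge0$ by taking lower semicontinuous majorants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}{\rm(a)}]
Let $\mathcal V_L$ be the set of adapted absolutely continuous $\theta$ with $\theta_0=x$ and $\EE\int_0^1|\dot\theta|\le L$. We claim that
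\begin{equation}\label{eq:epsn}
\eps_n(L):=\sup_{\theta\in\mathcal V_L}\EE\int_0^1|b_v-b^n_v|(\theta_v+z_v)\dd v\longrightarrow0 .
\end{equation}
If $q<\infty$, this follows from Lemma \ref{lem:krylov}, because $b^n\to b$ in $L^\rho_tL^q$. If $q=\infty$, the lemma with a large finite exponent shows that null sets do not matter, so we may take $b$ bounded. We then apply the lemma to $|b-b^n|1_{\{|y|\le R\}}$. The remaining part is controlled by $\int_0^1\PP(|\theta_v+z_v|>R)\dd v$, which tends to $0$ as $R\to\infty$, uniformly on $\mathcal V_L$.

For any absolutely continuous $\theta$ with $\theta_0=x$ and any $r\le t$, the chain rule gives
\begin{equation}\label{eq:alekseev}
\varphi^n_{r,t}(\theta_r)-\theta^n_t=\int_0^r\nabla\varphi^n_{v,t}(\theta_v)\big(\dot\theta_v-b^n_v(\theta_v+z_v)\big)\dd v .
\end{equation}

\emph{Uniqueness.} Let $\theta$ be a solution and $\tau=1\wedge\inf\{t:\int_0^t|\dot\theta|\ge L\}$. Take $r=t\wedge\tau$ in \eqref{eq:alekseev}, condition on $\cF_v$ under the integral, and use \eqref{eq:L1}. We get
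\[
\EE\big[|\theta_t-\theta^n_t|1_{\{\tau=1\}}\big]\lesssim\eps_n(L).
\]
Since $\PP(\tau=1)\to1$ as $L\to\infty$, we have $\theta^n_t\to\theta_t$ in probability. This determines $\theta$.

\emph{Existence.} All $\theta^n$ belong to one set $\mathcal V_L$. This is clear for $q=\infty$. For $q<\infty$ it follows from Lemma \ref{lem:krylov} with $f=|b^n|$, applied on intervals so short that the last term can be absorbed. Taking $\theta=\theta^k$ in \eqref{eq:alekseev} gives
\[
\sup_t\EE|\theta^k_t-\theta^n_t|\lesssim\eps_k(L)+\eps_n(L).
\]
In $L^1(\Omega\times[0,1])$, the distance from $\dot\theta^n$ to $b^l(\theta^n+z)$ is at most $\eps_n(L)+\eps_l(L)$. Each $b^l$ is Lipschitz, so $(\dot\theta^n)$ is Cauchy in this space. Hence $\theta^n$ converges to some $\theta\in\mathcal V_L$, and $\dot\theta=\lim_lb^l(\theta+z)$. By \eqref{eq:epsn}, this limit is $b(\theta+z)$.
\end{proof}

\subsection{Distributional drifts}
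We show that two solutions from the same point separate by $O(h^{1+\delta})$ in time $h$, and then add up these errors with \eqref{eq:L1}. The sewing bound with exponent $\frac12$ in Step 1 follows \cite{BM}.

\begin{proof}[Proof of Theorem \ref{thm:strong}{\rm(b)}]
Increasing $\sigma$ slightly, we may assume that $b^n\to b$ in $L^\infty_t\cC^{-\sigma}$, and likewise for $\tilde b$. Put
\[
\gamma=\frac{1+H}2,\qquad2\delta=\frac{1-H}2-\sigma H>0,\qquad[\theta]=\sup_{u<v}\frac{\|\theta_{u,v}\|_2}{(v-u)^\gamma}.
\]
The supremum is taken over the time interval under consideration.

\emph{Step 1: sewing estimates.} Let $f$ be regular with $\|f\|_{-\sigma,\infty}\le1$. For $\cF_s$-measurable $Y$ put $A_{s,t}(Y)=\int_s^t\EE_sf_v(Y+z_v)\dd v$, and write $h=t-s$. Applying \eqref{eq:onepoint} with $\eps=\delta$ to $f$ and $\nabla f$, we get
\[
|A_{s,t}(Y)|\lesssim h^{\gamma+\delta},\qquad|A_{s,t}(Y)-A_{s,t}(Y')|\lesssim h^{1-\gamma+\delta}|Y-Y'| .
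\]
Their geometric mean gives $|A_{s,t}(Y)-A_{s,t}(Y')|\lesssim h^{1/2+\delta}|Y-Y'|^{1/2}$.

Let $\theta,\theta'$ be continuous and adapted, with $[\theta],[\theta']<\infty$. For $s\le u\le t$,
\[
\EE_s\big[A_{s,t}(\theta_s)-A_{s,u}(\theta_s)-A_{u,t}(\theta_u)\big]=\EE_s\big[A_{u,t}(\theta_s)-A_{u,t}(\theta_u)\big],
\]
and the $L^2$ norm of this is $\lesssim[\theta]h^{1+\delta}$. Since $f$ is bounded and Lipschitz, the difference $\int_s^tf_v(\theta_v+z_v)\dd v-A_{s,t}(\theta_s)$ is $O(h)$, and its conditional expectation is $O(h^{1+\gamma})$ in $L^2$. We apply Lemma \ref{lem:ssl} to $A_{s,t}(\theta_s)$ and to $A_{s,t}(\theta_s)-A_{s,t}(\theta'_s)$. This yields
\begin{align}
\Big\|\int_s^tf_v(\theta_v+z_v)\dd v\Big\|_2&\lesssim h^{\gamma+\delta}+[\theta]h^{1+\delta},\label{eq:sew1}\\
\Big\|\int_s^t\big(f_v(\theta_v+z_v)-f_v(\theta'_v+z_v)\big)\dd v\Big\|_2&\lesssim h^{\frac12+\delta}\sup_{u\in[s,t]}\|\theta_u-\theta'_u\|_2^{\frac12}+([\theta]+[\theta'])h^{1+\delta}.\label{eq:sew2}
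\end{align}

\emph{Step 2: comparison with a regular drift.} Let $g$ be a regular drift in a fixed bounded subset of $L^\infty_tB^\beta_p\cap L^\infty_t\cC^{-\sigma}$, with flow $\varphi^g$. Any adapted trajectory $\theta'$ of $\varphi^g$ is Lipschitz. On an interval of length $h$, \eqref{eq:sew1} gives $[\theta']\lesssim1+h^{1-\gamma+\delta}[\theta']$. Absorbing the last term on short intervals, we find $[\theta']\lesssim1$, uniformly in $g$ and in the starting point.

Let $\theta$ be a solution for $b$, and put $\eta=\|b-g\|_{-\sigma,\infty}$. Constants may now depend on $[\theta]$. On $[s,s+h]$ let $\theta'=\varphi^g_{s,\cdot}(\theta_s)$ and $E=\sup_u\|\theta_u-\theta'_u\|_2<\infty$. We have
\[
\theta_u-\theta'_u=\lim_n\int_s^u(b^n_v-g_v)(\theta_v+z_v)\dd v+\int_s^u\big(g_v(\theta_v+z_v)-g_v(\theta'_v+z_v)\big)\dd v .
\]
By Fatou's lemma, \eqref{eq:sew1} and \eqref{eq:sew2}, we get $E\lesssim\eta h^\gamma+h^{1/2+\delta}E^{1/2}+h^{1+\delta}$. Therefore
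\begin{equation}\label{eq:local}
E\lesssim\eta h^\gamma+h^{1+\delta}.
\end{equation}
With $t_k=kt/N$, the flow property gives
\[
\theta_t-\varphi^g_{0,t}(x)=\sum_{k=1}^N\Big(\varphi^g_{t_k,t}(\theta_{t_k})-\varphi^g_{t_k,t}\big(\varphi^g_{t_{k-1},t_k}(\theta_{t_{k-1}})\big)\Big).
\]
By \eqref{eq:L1} and \eqref{eq:local}, the $L^1$ norm of this sum is $\lesssim\eta N^{1-\gamma}+N^{-\delta}$. Take $N=\lceil1/\eta\rceil$, or let $N\to\infty$ if $\eta=0$. Using \eqref{eq:L1} once more, we conclude that
\begin{equation}\label{eq:compare}
\sup_t\EE|\theta_t-\varphi^g_{0,t}(\tilde x)|\lesssim|x-\tilde x|+\|b-g\|_{-\sigma,\infty}^\delta .
\end{equation}

\emph{Step 3: conclusion.} Taking $g=b^n$ in \eqref{eq:compare} shows that every solution is the limit of $\theta^n$. This proves uniqueness.

Since $\sup_k[\theta^k]<\infty$, we can also apply \eqref{eq:compare} with $(b^k,\theta^k)$ in place of $(b,\theta)$. So $(\theta^n)$ is Cauchy in $C([0,1];L^1(\Omega))$. Its limit $\theta$ satisfies $[\theta]\lesssim1$, and has a continuous version because $2\gamma>1$. By \eqref{eq:sew1},
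\[
\Big\|\theta^n_t-x-\int_0^tb^k_v(\theta^n_v+z_v)\dd v\Big\|_2\lesssim\|b^n-b^k\|_{-\sigma,\infty}.
\]
Letting $n\to\infty$ and then $k\to\infty$ shows that $\theta$ is a solution. Finally, \eqref{eq:stabY} follows from \eqref{eq:compare} with $g=\tilde b^n$ and $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (i) we may take $\beta<0$. Then \eqref{eq:sub} holds with $p=\infty$, because $\frac12-\frac1{2H}>1-\frac1H$.

In (ii) and (iii) we use $L^q\subset B^0_q$ if $q\ge2$, and $L^q\subset B_2^{d/2-d/q}$ if $q<2$. In (iii), admissibility is then exactly the stated assumption. In (ii) with $q<2$ we need $\frac1q<\frac1{2H}$, which follows from $\frac2q\le1+\frac1q<\frac1H$.

In (iv) we have $\beta>0$, so $B^\beta_p\subset L^q$ whenever $q\ge p$ and $\frac dq>\frac dp-\beta$. By \eqref{eq:sub}, one such $q$ satisfies $\frac dq<\frac1H-1$.
\end{proof}

\subsection{Flows and path-by-path uniqueness}

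\begin{proof}[Proof of Theorem \ref{thm:flow}{\rm(i)}]
First let $b,\tilde b$ be regular, and suppose that $\eta=|x-\tilde x|+\|b-\tilde b\|_{\beta-1,p}>0$. For $\lambda\in[0,1]$, solve the equation with drift $b^{(\lambda)}=b+\lambda(\tilde b-b)$, starting from $x+\lambda(\tilde x-x)$ at time $s$. Let $y$ be the derivative of the solution in $\lambda$. The vector $(y/\eta,1)$ has bounded initial value, and it solves the linear equation of Lemma \ref{lem:linear} with
\[
g=\begin{pmatrix}\nabla b^{(\lambda)}&(\tilde b-b)/\eta\\0&0\end{pmatrix},\qquad\|g\|_{\beta-1,p}\lesssim1 .
\]
Thus $\|y_t\|_m\lesssim\eta$. Integration in $\lambda$ gives \eqref{eq:stabI} for regular drifts.

Now let $b$ be general. By what we have just proved, Lemma \ref{lem:linear} and the flow property,
\begin{align*}
\|\varphi^n_{s,t}(x)-\varphi^{n+1}_{s,t}(x)\|_m&\lesssim2^{-n},\\
\|\varphi^n_{s,t}(x)-\varphi^n_{s',t'}(x')\|_m&\lesssim|s-s'|^\delta+|t-t'|^\delta+|x-x'|
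\end{align*}
for all $m$. We interpolate these bounds and apply Kolmogorov's theorem. It shows that the supremum of $|\varphi^n-\varphi^{n+1}|$ over any compact set has $L^m$ norm $\lesssim2^{-n/2}$. So $\varphi^n$ converges almost surely and locally uniformly. The flow property, the second bound above and \eqref{eq:stabI} pass to the limit.

Let $\kappa<1$. The increments of $\varphi_{s,t}(x)-\varphi_{s,t}(x')$ in $(s,t)$ have $L^m$ norm
\[
\lesssim|x-x'|^\kappa(|s-s'|+|t-t'|)^{\delta(1-\kappa)}.
\]
Kolmogorov's theorem in $(s,t)$ gives $\|\sup_{s,t}|\varphi_{s,t}(x)-\varphi_{s,t}(x')|\|_m\lesssim|x-x'|^\kappa$. A second application, in $x$, gives the H\"older continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}{\rm(ii)}]
We use the flow as in Shaposhnikov's proof \cite{Shap} of Davie's theorem. Apply Lemma \ref{lem:avg} to the blocks $\Delta_nb$, with $\eta=1$, $\rho=\infty$ and $\sigma$ slightly larger than $1-\beta$. The resulting bounds are summable in $n$. So, almost surely, $T^{b^n}$ converges to a limit $T^b$ in all the norms $\|\cdot\|_{\gamma,1,R}$. Fix a realization for which this and part (i) hold.

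For $x$ in a bounded set, the paths $\varphi^n_{s,\cdot}(x)$ stay in a fixed ball. By \eqref{eq:young} and absorption on short intervals, their $\gamma$-H\"older seminorms are bounded uniformly in $n,s,x$. Using \eqref{eq:young} again and letting $n\to\infty$, we obtain
\[
|\varphi_{s,t}(x)-x-T^b_{s,t}(x)|\le C|t-s|^{2\gamma},
\]
locally uniformly in $x$. Together with the flow property, this shows that $\varphi_{0,\cdot}(x)$ is a non-linear Young solution.

Let $\theta$ be any $\gamma$-H\"older solution. It satisfies $|\theta_{s,t}-T^b_{s,t}(\theta_s)|\le C|t-s|^{2\gamma}$, so $|\theta_t-\varphi_{s,t}(\theta_s)|\le C|t-s|^{2\gamma}$. Consequently $r\mapsto\varphi_{r,t}(\theta_r)$ is H\"older continuous of order $2\gamma\kappa$ for every $\kappa<1$. This order exceeds $1$ for $\kappa$ near $1$, so the map is constant. Hence $\theta_t=\varphi_{0,t}(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}{\rm(iii)}]
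Let $|b|\le M$, and let $\cK\subset C([0,1])$ be the compact convex set of $M$-Lipschitz paths starting from $x$. The solutions are the fixed points of the map $\Psi:\cK\to\cK$ given by the right side of \eqref{eq:ode}. As in \cite{Davie}, we first show that $\Psi$ is almost surely continuous.

For $f\ge0$ put $\Phi(f)=\sup_{\theta\in\cK}\int_0^1f_v(\theta_v+z_v)\dd v$. Choose $\sigma\in(\frac12,\frac1{2H})$, and then $\rho<\infty$ with $\frac1\rho<\min\{\sigma-\frac12,\frac12-\sigma H\}$. Then $L^\rho(\RR)\subset\cC^{1/2-\sigma}$. Lemma \ref{lem:avg} and \eqref{eq:young}, with $\eta=\frac12$ and $\gamma'=1$, give
\[
\EE\Phi(f)\lesssim\|f\|_{L^\rho([0,1]\times\RR)}
\]
for $f\in C^\infty_c$. By monotone convergence, the same holds for lower semicontinuous $f\ge0$.

Choose continuous functions $g^n$ with $|g^n|\le M$ and $\|(b-g^n)1_{\{|y|\le n\}}\|_{L^\rho}<2^{-n}$. Taking lower semicontinuous majorants, we see that $\Phi(|b-g^n|1_{\{|y|\le n\}})\to0$ almost surely. Also $\Phi(1_{\{|y|>n\}})\to0$, since $z$ is finite. Thus $\Psi$ is almost surely a uniform limit of continuous maps.

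By Schauder's theorem, the set of solutions is non-empty and compact. It is closed under pointwise maxima and minima, because two Lipschitz functions have the same derivative almost everywhere on the set where they agree. So it has a largest element $\theta^+$ and a smallest element $\theta^-$.

It remains to show that these are adapted. A solution on $[0,t]$ extends to $[0,1]$, by Schauder's theorem applied to the paths in $\cK$ that agree with it on $[0,t]$. Let $\cK_0$ be a countable dense subset of $\cK$. By compactness and the continuity of $\Psi$,
\[
\theta^+_t=\lim_{k\to\infty}\sup\Big\{\theta_t:\ \theta\in\cK_0,\ \sup_{[0,t]}|\theta-\Psi\theta|<1/k\Big\}.
\]
Hence $\theta^+$ is adapted, and so is $\theta^-$. By Corollary \ref{cor:main}(ii), they coincide almost surely.
\end{proof}

\subsection{Optimality of the exponents}
The first example exploits a second-order resonance between the drift and the noise. For Markovian noise, the effect of such resonances below the exponent $\frac12-\frac\alpha2$ is studied by Kremp and Perkowski \cite{KP}.

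\begin{proof}[Proof of Theorem \ref{thm:sharp}]
(i) For $n\in\NN$ put $\omega=n^{1/H}$, $L=(\omega/n)^{1/2}$ and $b_t(x)=L\cos(nx-\omega t)$. Then $\|b\|_{\beta,\infty}\lesssim n^{\beta+\frac1{2H}-\frac12}\to0$. Define
\[
w_1(r,x)=\int_r^1b_v(x+z_v)\dd v,\qquad w_2(r,x)=\int_r^1b_v(x+z_v)\,\partial_xw_1(v,x)\dd v .
\]
Let $\theta_r=\varphi_{0,r}(0)$. Differentiating $\theta_r+w_1(r,\theta_r)+w_2(r,\theta_r)$ gives
\begin{equation}\label{eq:res}
\theta_1=w_1(0,0)+w_2(0,0)+\int_0^1b_r(\theta_r+z_r)\,\partial_xw_2(r,\theta_r)\dd r .
\end{equation}
With $P_v=n(x+z_v)-\omega v$, we have
\[
w_2(r,x)=-\frac\omega2\iint_{r<v<v'<1}\big(\sin(P_{v'}+P_v)+\sin(P_{v'}-P_v)\big)\dd v\dd v' .
\]
The second sine does not depend on $x$. For $\cF_r$-measurable $x$, the phase $P_{v'}+P_v$ equals $2nz_{r,v}+nz_{v,v'}$ plus an $\cF_r$-measurable term. By Definition \ref{def:LND}(i),
\[
\iint_{r<v<v'<1}\big|\EE_re^{i(P_{v'}+P_v)}\big|\dd v\dd v'\lesssim\omega^{-2}.
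\]
Hence $|\EE_r\partial_xw_2(r,\theta_r)|\lesssim n/\omega=L^{-2}$, and the last term of \eqref{eq:res} has mean $O(1/L)$. Similarly $\EE w_1(0,0)=O(L/\omega)$, and the first sine contributes $O(1/\omega)$ to $\EE w_2(0,0)$. All three errors tend to zero.

Since $z$ is symmetric, we are left with
\[
\EE\theta_1=o(1)+\frac12\int_0^1\int_0^{\omega(1-v)}\sin(y)\,\EE\cos(nz_{v,v+y/\omega})\dd y\dd v .
\]
By \eqref{eq:scale}, the expectation lies between $0$ and $\exp(-y^{\alpha H}/(\alpha H))$. For $v>0$ it converges to $\exp(-c_0y^{\alpha H})$, with a constant $c_0\in(0,\infty)$. Therefore
\[
\EE\theta_1\longrightarrow\frac12\int_0^\infty\sin(y)\exp(-c_0y^{\alpha H})\dd y .
\]
The limit is positive, because the exponential is strictly decreasing.

(ii) Take the shear $b(x)=n^{-\beta}\cos(nx_1)e_2$, which is bounded in $\cC^\beta$ uniformly in $n$. Then
\[
\partial_1\varphi^2_{0,1}(x)=-n^{1-\beta}\int_0^1\sin\big(n(x_1+z^1_v)\big)\dd v,
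\]
where superscripts denote coordinates. The second moments at $x_1=0$ and at $x_1=\pi/(2n)$ add up to
\[
n^{2-2\beta}\int_0^1\!\!\int_0^1\EE\cos\big(n(z^1_v-z^1_{v'})\big)\dd v\dd v'\ge n^{2-2\beta}\int_0^1\!\!\int_0^1e^{-c_0n^\alpha|v-v'|^{\alpha H}}\dd v\dd v' .
\]
The right side is $\gtrsim n^{2-2\beta-1/H}$, which tends to infinity.
\end{proof}

\appendix

\section{Stochastic sewing lemma}

We use L\^e's stochastic sewing lemma \cite[Theorem 2.1]{Le}, including its uniqueness statement, in the following form. Write $\delta_uA_{s,t}=A_{s,t}-A_{s,u}-A_{u,t}$.

\begin{lem}\label{lem:ssl}
Let $m\ge2$, and let $A_{s,t}\in L^m(\Omega)$ be $\cF_t$-measurable for $s\le t$ in some interval. Suppose that, for some $a_1>1$ and $a_2>\frac12$ and all $s\le u\le t$,
\[
\|\EE_s\delta_uA_{s,t}\|_m\le C_1(t-s)^{a_1},\qquad\|\delta_uA_{s,t}\|_m\le C_2(t-s)^{a_2}.
\]
Let $\mathcal I$ be an adapted process such that, for some $\eps>0$,
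\[
\|\mathcal I_{s,t}-A_{s,t}\|_m=O\big((t-s)^{\frac12+\eps}\big),\qquad\|\EE_s(\mathcal I_{s,t}-A_{s,t})\|_m=O\big((t-s)^{1+\eps}\big).
\]
Then $\|\mathcal I_{s,t}-A_{s,t}\|_m\le C\big(C_1(t-s)^{a_1}+C_2(t-s)^{a_2}\big)$, where $C$ depends only on $m,a_1,a_2$.
\end{lem}

\section{Averaged fields and non-linear Young integration}\label{app:young}

Let $\eta\in(0,1]$, and let $C^\eta_R$ be the space of $\eta$-H\"older functions on $\{|x|\le R\}$, which are Lipschitz if $\eta=1$. For a field $T_t(x)$ put
\[
\|T\|_{\gamma,\eta,R}=\sup_{s<t}(t-s)^{-\gamma}\|T_{s,t}\|_{C^\eta_R}.
\]
Let $\theta$ be a $\gamma'$-H\"older path in this ball, with $\gamma+\eta\gamma'>1$. The non-linear Young integral $\int T_{\dd r}(\theta_r)$ is the limit of the Riemann sums $\sum T_{u,v}(\theta_u)$. It satisfies
\begin{equation}\label{eq:young}
\Big|\int_s^tT_{\dd r}(\theta_r)-T_{s,t}(\theta_s)\Big|\lesssim\|T\|_{\gamma,\eta,R}\,[\theta]_{C^{\gamma'}([s,t])}^\eta(t-s)^{\gamma+\eta\gamma'},
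\end{equation}
see \cite{CG}. For the averaged field $T^f_t(x)=\int_0^tf_v(x+z_v)\dd v$ of a bounded $f$ that is Lipschitz in space, the integral equals $\int f_v(\theta_v+z_v)\dd v$. A \emph{non-linear Young solution} of \eqref{eq:ode} is a path satisfying $\theta_t=x+\int_0^tT^b_{\dd r}(\theta_r)$, where $T^b=\lim_nT^{b^n}$. This is the notion used in \cite{CG,HP,HL}. The following estimate is obtained by the method of \cite{HP}.

\begin{lem}\label{lem:avg}
Let $\sigma>0$, $\rho\in(2,\infty]$, $\eta\in(0,1]$ and $\frac12<\gamma<1-\sigma H-\frac1\rho$. If $f$ and all its spatial derivatives are bounded, then
\[
\EE\|T^f\|_{\gamma,\eta,R}\le C_R\|f\|_{L^\rho_t\cC^{\eta-\sigma}}.
\]
\end{lem}

\begin{proof}
Assume that the norm on the right is $1$. Choose $\bar\sigma>\sigma$ and $\bar\gamma>\gamma$ with $\bar\gamma<1-\bar\sigma H-\frac1\rho$. Let $\mathcal I=\nabla^kT^{\Delta_jf}(x)$ with $k\le2$. By \eqref{eq:onepoint} and H\"older's inequality in time,
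\[
|\EE_s\mathcal I_{s,t}|\lesssim2^{j(k-\eta+\sigma-\bar\sigma)}(t-s)^{\bar\gamma}.
\]
Apply Lemma \ref{lem:ssl} to $A_{s,t}=\EE_s\mathcal I_{s,t}$, for which $C_1=0$. It gives the same bound for $\|\mathcal I_{s,t}\|_m$, for every $m\ge2$.

Cover $\{|x|\le R\}$ by $O(2^{jd})$ balls of radius $2^{-j}$, and use the rescaled embedding $W^{1,m}\subset L^\infty$, $m>d$, on each of them. For $k=0,1$, the supremum over $|x|\le R$ then obeys the same bound with an extra factor $2^{jd/m}$. By interpolation,
\[
\big\|\,\|T^{\Delta_jf}_{s,t}\|_{C^\eta_R}\big\|_m\le C_R\,2^{j(\sigma-\bar\sigma+d/m)}(t-s)^{\bar\gamma}.
\]
For large $m$ this is summable in $j$. Kolmogorov's theorem in the time variable completes the proof.
\end{proof}

\end{document}
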